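\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\fro}[1]{\|#1\|_F}
\newcommand{\op}[1]{\|#1\|_2}
\newcommand{\row}[1]{\|#1\|_{2,\infty}}
\newcommand{\wn}[2]{\|#1\|_{(#2)}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Res}{\mathcal R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Gradient Descent Completes Low-Rank Matrices\\ from Nearly Every Incoherent Starting Point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The known convergence rates of plain gradient descent for matrix completion need a starting point that is close to the solution or close to zero. Rates from other starting points have required a penalty on the rows of the factor and noise injected during the run. We show that the plain method converges quickly from nearly every incoherent starting point.

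Let $M$ be an $n\times n$ positive semidefinite matrix of rank $r$, coherence $\mu$ and condition number $\kappa$, of which $n\cdot\mathrm{poly}(\mu,\kappa,r,\log n)$ random entries are observed. Take any $n\times r$ matrix whose rows are not much longer than those of the true factor. It may be a saddle point, and it may be chosen by an adversary who has seen the data. Perturb it once, by Gaussian noise as small as $n^{-10}$. With high probability, gradient descent on the unpenalized squared loss then reaches accuracy $\epsilon$ in $\mathrm{poly}(\mu,\kappa,r,\log n)\cdot\log(1/\epsilon)$ iterations. Ordinary Gaussian initialization at the scale of the solution is a special case. The result extends to noisy entries and, with the usual balancing term, to rectangular matrices. We also show that the restriction on the rows cannot be dropped. The proof bounds the volume of the set of starting points that linger near saddle points.
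\end{abstract}

\section{Introduction}
Matrix completion is the problem of recovering a low-rank matrix from a small fraction of its entries \cite{CR}. A common way to solve it is to write the unknown matrix as $UU^\top$, start $U$ somewhere convenient, and run gradient descent on the squared error over the observed entries. The objective is non-convex and has saddle points. The theory of this method is well developed near the solution and much less so away from it.

Jain, Jin, Kakade and Netrapalli \cite{JJKN} asked whether gradient descent converges \emph{globally} and at a \emph{good rate} on the non-convex problems of machine learning, and named matrix completion among them. They proved that it does for the squareroot of a fully observed positive definite matrix. There the saddle points lie on the explicit surface $\sigma_{\min}(U)=0$, and the iterates keep their distance from it without any help.

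We answer the question for matrix completion. The new difficulty is that, at low rank and with missing entries, the set that must be avoided depends on the sample and has no known formula.

\subsection{Related work}
Most guarantees for non-convex matrix completion start from a spectral estimate \cite{KMO,JNS,SL,ZL}. Ma, Wang, Chi and Chen \cite{MWCC} showed that from such a start plain gradient descent converges linearly, with no penalty or projection. Chen, Liu and Li \cite{CLL} extended this to rectangular matrices. Cai, Lu and You \cite{CLY} recently obtained a nearly optimal sample size for Riemannian methods with a multiscale spectral start.

A second line of work studies the landscape. Once a penalty on the row norms is added, all local minima are global and the saddle points are strict \cite{GLM,GJZ}. Gradient descent avoids strict saddle points from almost every start \cite{LSJR}, but Du et al.\ \cite{Du} showed that it can take exponential time to do so. Polynomial rates follow if noise is injected during the run \cite{Jin}.

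A third line follows the trajectory from a particular random start. Chen, Chi, Fan and Ma \cite{CCFM} did so for phase retrieval, a rank-one problem with Gaussian data. For matrix sensing, a very small start makes the first iterations act like a spectral method \cite{SS}. For matrix completion, Kim and Chung \cite{KC} treated rank one with a small Gaussian start. Closest to our work, Ma and Fattahi \cite{MF} treated positive semidefinite matrices of any rank. Their exact recovery theorem needs a start of norm $O(1/n)$ whose direction has constant alignment with the column space of $M$. A Gaussian matrix with $r\ll n$ columns does not have this alignment. To our knowledge, no rate was known for plain gradient descent from a random start at the scale of the solution, or from a general incoherent start.

\subsection{Our contribution}
\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.3}
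\begin{tabular}{|l|l|c|c|}
\hline
\textbf{Result} & \textbf{Starting point} & \textbf{Row penalty} & \textbf{Noise during run}\\\hline
\textbf{This paper} & any incoherent point, perturbed once & no & no\\\hline
\cite{MWCC,CLL} & spectral estimate & no & no\\\hline
\cite{KC} & small Gaussian, $r=1$ & no & no\\\hline
\cite{MF} & small and aligned with $M$ & no & no\\\hline
\cite{GLM,GJZ,Jin} & arbitrary & yes & yes\\\hline
\end{tabular}
\caption{Convergence rates for gradient descent on matrix completion, and what they assume. For fixed $\mu,\kappa,r$, all use $n\cdot\mathrm{polylog}(n)$ entries.}
\label{tab}
\end{table}

We prove that the incoherent starting points from which gradient descent is slow form a set of exponentially small volume. It follows that one tiny perturbation of any incoherent point is, with high probability, a good start. With step size $\eta$, accuracy $\epsilon$ is reached after
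\[
O\Big(\frac{\kappa}{\eta}\Big(r^2\log n+\log\frac1\epsilon\Big)\Big)
\]
iterations. Both $1/\eta$ and the number of observed entries per row need only be polynomial in $\mu,\kappa,r$ and $\log n$. Table~\ref{tab} compares this with earlier work. The degree of our polynomial is a large constant, so our sample size is worse than what is known from a spectral start. The gain is in the set of starting points.

The only properties of the sample that we use are three deterministic conditions, the main one being a spectral gap. No leave-one-out argument is needed, which is why the start may depend on the data.

\medskip\noindent\textbf{Outline}: Section~\ref{sec:not} fixes the model. Section~\ref{sec:res} gives the algorithm, the idea of the analysis and the theorems. Section~\ref{sec:proof} derives the main theorem from a sequence of lemmas, and Section~\ref{sec:conc} lists what remains open. The appendices prove the lemmas and the other theorems.

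\section{Notation}\label{sec:not}
We write $u_i$ for row $i$ of $U$, viewed as a column vector, and $|u_i|$ for its length. We set $\row U=\max_i|u_i|$. The operator norm is $\op\cdot$, the entrywise product is $\circ$, the pseudoinverse is $X^\dagger$, and $[S;K]$ is $S$ stacked on top of $K$.

The target is $M=V\Sigma V^\top\in\R^{n\times n}$ with $n\ge3$. Here $V\in\R^{n\times r}$ has orthonormal columns and $\row V^2\le\mu r/n$. We normalize $\op M=1$, so that $\Sigma$ is diagonal with entries in $[1/\kappa,1]$. We let $\dist(U)=\min_O\fro{U-V\Sigma^{1/2}O}$, the minimum being over orthogonal $O$.

The observed positions form a symmetric set $\Omega\subseteq[n]^2$, with sampling rate $p$. Let $\Xi$ have entries $\xi_{ij}=p^{-1}\mathbf 1\{(i,j)\in\Omega\}$, and let $E$ have entries $e_{ij}=\xi_{ij}-1$. We call $\Omega$ \emph{$\delta$-regular} if, for every $i$,
\begin{equation}\label{eq:reg}
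\op E\le\delta n,\qquad \sum_j\xi_{ij}\le2n,\qquad \Big\|\sum_je_{ij}v_jv_j^\top\Big\|_2\le\delta .
\end{equation}
In the \emph{Bernoulli model} each pair $i\le j$ is observed independently with probability $p$. By the matrix Bernstein inequality \cite{Tropp}, for $\delta\le1$ and a universal constant $C$, the set $\Omega$ is then $\delta$-regular with probability at least $1-n^{-10}$ whenever $np\ge C\delta^{-2}\mu r\log n$.

The first condition in \eqref{eq:reg} gives, for all $X,Y\in\R^{n\times r}$,
\begin{equation}\label{eq:had}
\op{E\circ XY^\top}\le\delta n\row X\row Y,\qquad
\Big(\sum_i\Big\|\sum_je_{ij}x_jy_j^\top\Big\|_F^2\Big)^{1/2}\le\delta n\row X\fro Y .
\end{equation}
For the first bound, write $a^\top(E\circ XY^\top)c=\ip{\diag(a)X}{E\diag(c)Y}$. For the second, apply $E$ to the matrix with rows $x_j\otimes y_j$. Spectral gap conditions of this kind were used for matrix completion in \cite{BJ}.

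\section{Our Results}\label{sec:res}
Algorithm~\ref{alg} is gradient descent with a fixed step size on
\begin{equation}\label{eq:obj}
f(U)=\frac1{4p}\sum_{(i,j)\in\Omega}\big(\ip{u_i}{u_j}-M_{ij}\big)^2,\qquad U\in\R^{n\times r}.
\end{equation}
One iteration costs $O(|\Omega|r)$ operations.

\begin{algorithm}[h]
\caption{Gradient descent for matrix completion}\label{alg}
\begin{algorithmic}
\REQUIRE the entries of $M$ on $\Omega$, a starting point $U_0\in\R^{n\times r}$, a step size $\eta$
\FOR{$t=0,1,2,\dots$}
\STATE $U_{t+1}=U_t-\eta\,\big(\Xi\circ(U_tU_t^\top-M)\big)U_t$
\ENDFOR
\end{algorithmic}
\end{algorithm}

\subsection{Warmup -- Gradient flow with all entries observed}
When nothing is missing and time is continuous, the column space of $U$ follows a linear flow. This is classical; see \cite{YHM}.

\begin{lemma}\label{lem:warm}
Let $\dot U=(M-UU^\top)U$ and $U(0)=VS+W$ with $V^\top W=0$. Then $U(t)=(Ve^{t\Sigma}S+W)K(t)$ for an invertible $r\times r$ matrix $K(t)$.
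\end{lemma}
\begin{proof}
Let $\dot K=-KU^\top U$ and $K(0)=I$. Both $U(t)$ and $e^{tM}U(0)K(t)$ solve the linear equation $\dot Y=MY-YU^\top U$, with the same initial value.
\end{proof}

If $S$ is singular, then so is $V^\top U(t)$ for all $t$, and the flow never finds $M$. Otherwise the column space of $U(t)$ aligns with $V$ in time about $\kappa\log(\op W/\sigma_{\min}(S))$. So the surface $\det S=0$ plays the part that $\sigma_{\min}(U)=0$ plays in \cite{JJKN}.

\subsection{Approach}
Missing entries destroy this picture. At a Gaussian start the entries of $S$ have size $n^{-1/2}$, while our bound on the sampling error in the gradient is only $1/\mathrm{polylog}(n)$. The surface $\det S=0$ is no longer invariant, and we know no potential function to replace $\sigma_{\min}(S)$.

We therefore estimate the volume of the slow starting points without locating them. We group the runs into \emph{tubes}, where the runs in one tube stay close to each other for $T$ steps. We then prove two facts.
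\begin{itemize}
\item In a tube that has not escaped by step $T$, the run depends on its starting point with sensitivity about $e^{\eta T/\kappa}$. The starting points of such a tube therefore have volume about $e^{-\eta T/\kappa}$.
\item The number of tubes grows only polynomially in $\eta T$.
\end{itemize}
The first fact does not follow from the strict saddle property. In the example of \cite{Du}, the direction that leaves one saddle point has been contracted at the previous one. We derive both facts from the linear structure in Lemma~\ref{lem:warm}, which survives sampling after a small time-dependent change of basis.

Weighing expansion against the number of orbits is the method of Bowen and Ruelle \cite{BR} for hyperbolic flows. The change of basis is a discrete form of Levinson's theorem \cite{Lev}. The count of tubes uses Warren's bound on sign patterns \cite{War}, in the spirit of Yomdin's use of real algebraic geometry in dynamics \cite{Yom}.

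\subsection{Guarantees}
The theorems have two further parameters. The first, $\nu\ge1$, bounds the rows of the starting point. The second, $\ell\ge\log(8n\kappa\nu)$, sets the failure probability and the smallest perturbation allowed. For universal constants $C_0$ and $C$, fixed in Section~\ref{sec:proof}, put
\begin{equation}\label{eq:par}
\alpha=\mu\kappa r\nu\ell,\qquad T=\big\lceil C_0\kappa r^2\ell/\eta\big\rceil .
\end{equation}
The starting points that we consider are
\begin{equation}\label{eq:start}
U_0=\bar U+\frac{\rho}{\sqrt n}\,G,\qquad \row{\bar U}^2\le\frac\nu n,\qquad e^{-\ell}\le\rho\le\sqrt\nu ,
\end{equation}
where $G\in\R^{n\times r}$ has independent standard Gaussian entries. The center $\bar U$ is otherwise arbitrary and may depend on $M$ and $\Omega$.

\subsubsection{Noiseless setting}
\begin{theorem}\label{thm:main}
Let $\Omega$ be $\alpha^{-C}$-regular and let $0<\eta\le\alpha^{-C}$. For every $\bar U$ and $\rho$ as in \eqref{eq:start}, with probability at least $1-e^{-\ell}$ over $G$, Algorithm~\ref{alg} satisfies
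\[
\fro{U_tU_t^\top-M}\le\exp\Big(-\frac{\eta\,(t-3T)}{8\kappa}\Big)\qquad\text{for all }t\ge3T .
\]
\end{theorem}

\noindent\textbf{Remarks}:
\begin{itemize}
\item The choice $\bar U=0$, $\rho=1$ is Gaussian initialization at the scale of the solution. Small Gaussian initialization is covered as well.
\item Some perturbation is necessary. The rank of $U_t$ never increases, so every start of rank less than $r$ fails.
\item The time depends on $\rho$ through $\log(1/\rho)$. This is unavoidable, since near the origin $\fro{U_t}$ grows by a factor of at most $1+2\eta$ per step.
\end{itemize}

Taking $\ell=10\log n$ gives the statement in the abstract.

\begin{corollary}
There is a universal constant $C'$ such that the following holds. In the Bernoulli model, suppose that $np$ and $1/\eta$ are at least $(\mu\kappa r\nu\log n)^{C'}$. With probability at least $1-n^{-10}$, the set $\Omega$ has this property: for every $\bar U$ with $\row{\bar U}^2\le\nu/n$ and every $\rho\in[n^{-10},\sqrt\nu]$, with probability at least $1-n^{-10}$ over $G$, Algorithm~\ref{alg} reaches each accuracy $\epsilon\in(0,1)$ in $O\big(\eta^{-1}\kappa(r^2\log n+\log\frac1\epsilon)\big)$ iterations.
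\end{corollary}

Now let $M^\square=\frac12V_1\Sigma V_2^\top$ be the singular value decomposition of a general $n_1\times n_2$ matrix of rank $r$, scaled to have norm $\frac12$. Put $n=n_1+n_2$, and let $\mu$ be the coherence of $V=[V_1;V_2]/\sqrt2$. We use the standard balanced objective \cite{ZL,CLL}, a function of $U=[L;R]$:
\begin{equation}\label{eq:rect}
g(U)=\frac1p\sum_{(i,j)\text{ observed}}\big((LR^\top)_{ij}-M^\square_{ij}\big)^2+\frac14\fro{L^\top L-R^\top R}^2 .
\end{equation}

\begin{theorem}\label{thm:rect}
Let each entry of $M^\square$ be observed independently with probability $p$, where $np\ge\alpha^{3C}$, and let $0<\eta\le\alpha^{-C}$. With probability at least $1-n^{-10}$ over the sample, the conclusion of Theorem~\ref{thm:main} holds for gradient descent on $g$, with $\fro{L_tR_t^\top-M^\square}$ as the error.
\end{theorem}

\subsubsection{Noise stability}
Return to the positive semidefinite case, and suppose that Algorithm~\ref{alg} is given the entries of $M+Z$. The symmetric matrix $Z$ may depend on $M$, $\Omega$ and $\bar U$, but not on $G$.

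\begin{theorem}\label{thm:noise}
In the setting of Theorem~\ref{thm:main}, suppose that $\max_{ij}|Z_{ij}|\le\alpha/n$ and $\op{\Xi\circ Z}\le\alpha^{-C}$. Then with probability at least $1-e^{-\ell}$,
\[
\fro{U_tU_t^\top-M}\le\exp\Big(-\frac{\eta\,(t-3T)}{8\kappa}\Big)+40\kappa\sqrt r\,\op{\Xi\circ Z}\qquad\text{for }3T\le t\le4T .
\]
At $t=4T$ the first term is at most $e^{-\ell}$.
\end{theorem}

\subsubsection{Lower bound}
Theorem~\ref{thm:main} asks for more samples as the rows of the start get longer. The next result shows that some such restriction is needed: one long row makes gradient descent slow on a set of starting points with nonempty interior.

\begin{theorem}\label{thm:lb}
Suppose that $\sum_j\xi_{ij}\le2n$ for all $i$, that $np\ge\mu r$, and that $(1,1)\notin\Omega$. Let $h\ge1$ and $\eta\le1/(45h)$. If the rows of $U_0$ satisfy $20hp\le|u_1|^2\le40hp$ and $|u_j|^2\le h/n$ for $j\ge2$, then
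\[
\fro{U_tU_t^\top-M}\ge6hp\qquad\text{whenever}\quad\eta t\le\frac{h}{2\mu^2r^2}.
\]
\end{theorem}

For example, fix $\mu,\kappa,r$, let $np=\mathrm{polylog}(n)$, and take $h=1/(40p)$. Then there is an open set of starts with $\fro{U_0}\le2$ from which, for every small step size, the error exceeds $0.1$ until $\eta t=n/\mathrm{polylog}(n)$. For incoherent starts, Theorem~\ref{thm:main} gives $\eta t=O(\log n)$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
Write $U_0=VS+W$ with $V^\top W=0$. We fix $W$ and let $S\in\R^{r\times r}$ vary. The proof has three steps.
\begin{enumerate}
\item Describe the run by a $2r\times r$ matrix that obeys the fully observed dynamics, up to an error that is small and has a small Lipschitz constant.
\item Show that in any such system the values of $S$ that fail to escape have small volume.
\item Show that all other values of $S$ lead to the solution.
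\end{enumerate}
Lemma~\ref{lem:row} is proved here, and the other lemmas in Appendix~\ref{app:lem}. Throughout, $\Omega$ is $\delta$-regular. So that the lemmas also serve for Theorem~\ref{thm:noise}, we allow noise $Z$ with $|Z_{ij}|\le\alpha/n$ and $\op{\Xi\circ Z}\le\delta$.

\subsection{Reduction to a Small System}
The rows of the iterates grow slowly, wherever the iterates are.

\begin{lemma}\label{lem:row}
If $\eta\sum_j\xi_{ij}|u_j|^2\le1$, then row $i$ of the next iterate satisfies
\[
|u_i^+|^2\le|u_i|^2+\eta\sum_j\xi_{ij}\big((M_{ij}+Z_{ij})^2-\ip{u_i}{u_j}^2\big).
\]
\end{lemma}
\begin{proof}
Put $q_j=\ip{u_i}{u_j}$ and $m_j=M_{ij}+Z_{ij}$, so that $u_i^+=u_i-\eta\sum_j\xi_{ij}(q_j-m_j)u_j$. Expand the square and bound the term of order $\eta^2$ by Cauchy--Schwarz and the hypothesis. This gives
\[
|u_i^+|^2\le|u_i|^2-2\eta\sum_j\xi_{ij}(q_j-m_j)q_j+\eta\sum_j\xi_{ij}(q_j-m_j)^2=|u_i|^2+\eta\sum_j\xi_{ij}(m_j^2-q_j^2).\qedhere
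\]
\end{proof}

Let $A=\diag(\Sigma,0)\in\R^{2r\times2r}$, $\Lambda=I+\eta A$ and $\lambda=1+\eta/\kappa$.

\begin{definition}
Let $b\ge2$. A \emph{$(b,\eps)$-family} consists of an open ball $\mathcal B\subset\R^{r\times r}$, fixed positive semidefinite $2r\times2r$ matrices $Q_t=\diag(I_r,*)$, and polynomial maps $S\mapsto X_t(S)=[S_t;K_t]\in\R^{2r\times r}$ for $0\le t\le3T$, with $X_0=[S;I]$. We require that, for all $S,S'\in\mathcal B$ and $t<3T$,
\begin{gather}
X_{t+1}=\Lambda X_t(I-\eta H_t)+\eta N_t,\qquad H_t=X_t^\top Q_tX_t,\label{eq:fam}\\
\fro{N_t(S)}\le\eps,\qquad\fro{N_t(S)-N_t(S')}\le\eps\max_{s\le t}\fro{X_s(S)-X_s(S')}.\label{eq:N}
\end{gather}
We also require that $r$, $\kappa$, $3\eta T$, $\op{Q_t}$ and $\fro{X_t}$ are at most $b$, and that $\eta$ and $\lambda^{-T}$ are at most $\eps$.
\end{definition}

\begin{lemma}\label{lem:red}
There is a universal constant $C_2\ge3$ with the following property. Let $b=(\alpha+\eta T)^{C_2}$ and suppose that $\delta,\eta\le1/b$. Fix $W$ with $V^\top W=0$ and $\row W\le10\alpha/\sqrt n$. Let $\mathcal B=\{S:\fro S<10\alpha\}$, and for $S\in\mathcal B$ let $U_t$ be the run started at $VS+W$. Then $\row{U_t}^2\le b/n$ for $t\le4T$. Moreover, for every $\eps\ge\max\{b(\delta+\eta),\lambda^{-T}\}$ there is a $(b,\eps)$-family on $\mathcal B$ such that
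\[
\fro{U_t-VS_t}\le\eps+b\fro{K_t}\qquad(t\le3T).
\]
\end{lemma}

\subsection{Few Starting Points Stay Near the Saddle Surface}
From now on $\theta=b^{-C_1}$, where $C_1$ is a large universal constant, and we consider a $(b,\eps)$-family with $\eps\le\theta^2$. We write $x\lesssim y$ if $x\le b^cy$ for a universal constant $c$ that does not depend on $C_1$. We write $O_*(y)$ for a term of norm $\lesssim y$.

Each run is close to a sequence whose column space moves exactly linearly.

\begin{lemma}\label{lem:shadow}
For each $S\in\mathcal B$ there is $\tilde S\in\R^{r\times r}$ such that the sequence
\[
Y_0=[\tilde S;I],\qquad Y_{t+1}=\Lambda Y_t(I-\eta H_t),
\]
with $H_t$ as in \eqref{eq:fam}, satisfies $\fro{X_t-Y_t}\lesssim\eps$ for $t\le3T$. Both $X_t$ and $Y_t$ have rank $r$, and $\op{X_t^\dagger},\op{Y_t^\dagger}\lesssim1$.
\end{lemma}

We fix one such sequence for each $S$ and call it the \emph{shadow} of $S$. The column space of $Y_t$ is that of $[(I+\eta\Sigma)^t\tilde S;I]$. We say that $S$ is \emph{stuck} if
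\[
\sigma_{\min}\big((I+\eta\Sigma)^T\tilde S\big)\le1 .
\]
The corresponding values of $\tilde S$ plainly have small volume. That is not enough, because the map $S\mapsto\tilde S$ might compress volume. So we define the \emph{tube} of a point $S$ with shadow $(Y_t)$ to be the open set
\[
\mathcal O(S)=\Big\{S'\in\mathcal B:\ \max_{t\le T}\fro{X_t(S')-Y_t}<\theta\Big\}.
\]

\begin{lemma}\label{lem:tube}
If $S$ is stuck, then $\mathrm{vol}\,\mathcal O(S)\lesssim(4r)^{r^2}\lambda^{-T}$.
\end{lemma}

\begin{lemma}\label{lem:count}
The ball $\mathcal B$ can be partitioned into at most $b^{O(C_1r^2)}$ classes so that each class lies in the tube of each of its members.
\end{lemma}

Choose one stuck point from each class that has one. The tubes of these points cover all stuck points. Hence
\begin{equation}\label{eq:vol}
\text{the stuck points lie in a set of volume at most }b^{O(C_1r^2)}\lambda^{-T}.
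\end{equation}

\subsection{Convergence of the Remaining Runs}
\begin{lemma}\label{lem:free}
If $S$ is not stuck, then $\fro{K_{3T}}+\fro{S_{3T}S_{3T}^\top-\Sigma}\lesssim\eps$.
\end{lemma}

The last lemma is a local regularity estimate of the familiar kind \cite{SL,ZL}.

\begin{lemma}\label{lem:local}
Let $b\ge\alpha$ and $\delta,\eta\le\theta$. If $\row{U_t}^2\le b/n$ and $\dist(U_t)\le1/(4\sqrt\kappa)$, then
\[
\dist(U_{t+1})\le\Big(1-\frac\eta{8\kappa}\Big)\dist(U_t)+2\eta\sqrt r\,\op{\Xi\circ Z}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first fix the constants. Take $\delta=\alpha^{-C}$, $b=(\alpha+\eta T)^{C_2}$ and $\eps=\theta^2$. We may assume $\mu r\le n$, so that $2\le\alpha\le e^{2\ell}$. Since $\alpha+\eta T\le3C_0\alpha^2$,
\[
\log b\le C_2\big(\log(3C_0)+4\ell\big),\qquad\lambda^{-T}\le e^{-\eta T/(2\kappa)}\le e^{-C_0r^2\ell/2}.
\]
Choose $C_0\ge8$ so large that $\lambda^{-T}\le\eps$ and that the bound in \eqref{eq:vol} is at most $e^{-3r^2\ell}$. Now $b\le\alpha^{O(1)}$, so we can choose $C$ with $b(\delta+\eta)\le\eps$. All the lemmas then apply.

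Next we draw the start. With probability at least $1-e^{-2\ell}$, every row of $G$ has length at most $\sqrt r+\sqrt{6\ell}$. Then $\row{U_0}^2\le20\alpha/n$, so $S=V^\top U_0$ and $W=U_0-VS$ satisfy the conditions of Lemma~\ref{lem:red}. The matrix $S$ is Gaussian and independent of $W$, with density at most $(\sqrt n/\rho)^{r^2}\le e^{3r^2\ell/2}$. We condition on $W$ and use \eqref{eq:vol}. Outside an event of probability $e^{-2\ell}+e^{-3\ell/2}\le e^{-\ell}$, Lemma~\ref{lem:red} applies and $S$ is not stuck.

In that case Lemmas~\ref{lem:red} and~\ref{lem:free} give $\fro{U_{3T}-VS_{3T}}\lesssim\eps$. They also give
\[
\fro{(S_{3T}S_{3T}^\top)^{1/2}-\Sigma^{1/2}}\le\sqrt\kappa\,\fro{S_{3T}S_{3T}^\top-\Sigma}\lesssim\eps .
\]
By the polar decomposition of $S_{3T}$ we get $\dist(U_{3T})\lesssim\eps$, and in particular
\begin{equation}\label{eq:basin}
\dist(U_{3T})\le1/(4\sqrt\kappa).
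\end{equation}
So far we have not used $Z=0$.

Lemma~\ref{lem:local} now gives $\dist(U_t)\le\frac14e^{-\eta(t-3T)/(8\kappa)}$ for as long as the row bound holds. Up to step $4T$ it holds by Lemma~\ref{lem:red}. From step $4T$ on we have $\dist(U_t)\le e^{-\ell}\le n^{-1/2}$. Thus $\row{U_t}^2\le(\sqrt{\mu r}+1)^2/n\le b/n$, and the induction continues for all $t$. Finally, $\fro{U_tU_t^\top-M}\le\frac94\dist(U_t)$.
\end{proof}

\section{Conclusion}\label{sec:conc}
For matrix completion, plain gradient descent converges quickly from all incoherent starting points outside a set of exponentially small volume. The behavior found in \cite{JJKN} for the matrix squareroot thus persists at low rank and with most entries missing. Lemmas~\ref{lem:shadow}--\ref{lem:free} make no reference to sampling, and they apply to any algorithm that reduces to a $(b,\eps)$-family.

Several questions remain. Our exponents are far from optimal, and the step size is inverse polylogarithmic rather than constant. We do not show that the incoherent starts which never converge have measure zero. We also assume that the rank is known, and in the rectangular case we keep the balancing term.

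\begin{thebibliography}{99}\small
\bibitem{BJ} S.~Bhojanapalli and P.~Jain. Universal matrix completion. \emph{ICML}, 2014.
\bibitem{BR} R.~Bowen and D.~Ruelle. The ergodic theory of Axiom A flows. \emph{Invent. Math.} 29, 1975.
\bibitem{CLY} J.-F.~Cai, X.~Lu and J.~You. Near-optimal nonconvex matrix completion. arXiv:2609.17048, 2026.
\bibitem{CR} E.~Cand\`es and B.~Recht. Exact matrix completion via convex optimization. \emph{Found. Comput. Math.} 9, 2009.
\bibitem{CLL} J.~Chen, D.~Liu and X.~Li. Nonconvex rectangular matrix completion via gradient descent without $\ell_{2,\infty}$ regularization. arXiv:1901.06116, 2019.
\bibitem{CCFM} Y.~Chen, Y.~Chi, J.~Fan and C.~Ma. Gradient descent with random initialization: fast global convergence for nonconvex phase retrieval. \emph{Math. Program.} 176, 2019.
\bibitem{Du} S.~Du, C.~Jin, J.~Lee, M.~Jordan, B.~P\'oczos and A.~Singh. Gradient descent can take exponential time to escape saddle points. \emph{NeurIPS}, 2017.
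\bibitem{GJZ} R.~Ge, C.~Jin and Y.~Zheng. No spurious local minima in nonconvex low rank problems: a unified geometric analysis. \emph{ICML}, 2017.
\bibitem{GLM} R.~Ge, J.~Lee and T.~Ma. Matrix completion has no spurious local minimum. \emph{NeurIPS}, 2016.
\bibitem{GJ} P.~Goldberg and M.~Jerrum. Bounding the Vapnik--Chervonenkis dimension of concept classes parameterized by real numbers. \emph{Machine Learning} 18, 1995.
\bibitem{JJKN} P.~Jain, C.~Jin, S.~Kakade and P.~Netrapalli. Global convergence of non-convex gradient descent for computing matrix squareroot. \emph{AISTATS}, 2017. arXiv:1507.05854.
\bibitem{JNS} P.~Jain, P.~Netrapalli and S.~Sanghavi. Low-rank matrix completion using alternating minimization. \emph{STOC}, 2013.
\bibitem{Jin} C.~Jin, R.~Ge, P.~Netrapalli, S.~Kakade and M.~Jordan. How to escape saddle points efficiently. \emph{ICML}, 2017.
\bibitem{KMO} R.~Keshavan, A.~Montanari and S.~Oh. Matrix completion from a few entries. \emph{IEEE Trans. Inform. Theory} 56, 2010.
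\bibitem{KC} D.~Kim and H.~W.~Chung. Rank-1 matrix completion with gradient descent and small random initialization. \emph{NeurIPS}, 2023.
\bibitem{LSJR} J.~Lee, M.~Simchowitz, M.~Jordan and B.~Recht. Gradient descent only converges to minimizers. \emph{COLT}, 2016.
\bibitem{Lev} N.~Levinson. The asymptotic nature of solutions of linear systems of differential equations. \emph{Duke Math. J.} 15, 1948.
\bibitem{MWCC} C.~Ma, K.~Wang, Y.~Chi and Y.~Chen. Implicit regularization in nonconvex statistical estimation. \emph{Found. Comput. Math.} 20, 2020.
\bibitem{MF} J.~Ma and S.~Fattahi. Convergence of gradient descent with small initialization for unregularized matrix completion. \emph{COLT}, 2024. arXiv:2402.06756.
\bibitem{SS} D.~St\"oger and M.~Soltanolkotabi. Small random initialization is akin to spectral learning. \emph{NeurIPS}, 2021.
\bibitem{SL} R.~Sun and Z.-Q.~Luo. Guaranteed matrix completion via non-convex factorization. \emph{IEEE Trans. Inform. Theory} 62, 2016.
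\bibitem{Tropp} J.~Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12, 2012.
\bibitem{War} H.~Warren. Lower bounds for approximation by nonlinear manifolds. \emph{Trans. Amer. Math. Soc.} 133, 1968.
\bibitem{YHM} W.-Y.~Yan, U.~Helmke and J.~Moore. Global analysis of Oja's flow for neural networks. \emph{IEEE Trans. Neural Networks} 5, 1994.
\bibitem{Yom} Y.~Yomdin. Volume growth and entropy. \emph{Israel J. Math.} 57, 1987.
\bibitem{ZL} Q.~Zheng and J.~Lafferty. Convergence analysis for rectangular matrix completion using Burer--Monteiro factorization and gradient descent. arXiv:1605.07051, 2016.
\end{thebibliography}

\appendix
\section{Proofs of Lemmas in Section~\ref{sec:proof}}\label{app:lem}

\subsection{The reduction}
\begin{proof}[Proof of Lemma~\ref{lem:red}]
In this proof only, $\lesssim$ hides fixed powers of $\alpha+\eta T$ that do not depend on $C_2$. The constant $C_2$ is chosen at the end to exceed all of them.

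\emph{Rows.} We have $n\row{U_0}^2\le400\alpha^3$ and $\sum_j\xi_{ij}(M_{ij}+Z_{ij})^2\le8\alpha^2/n$. By induction, Lemma~\ref{lem:row} gives
\[
n\row{U_t}^2\le400\alpha^3+8\alpha^2\eta t\lesssim1\qquad(t\le4T).
\]
Its hypothesis holds at each step because $\eta\sum_j\xi_{ij}|u_j|^2\le2\eta n\row{U_t}^2\le1$. In particular $\fro{U_t}\lesssim1$.

\emph{The small system.} Let $J=[V,W]\in\R^{n\times2r}$ and $Q_t=J^\top J=\diag(I,W^\top W)$. Define
\begin{equation}\label{eq:Xdef}
X_0=[S;I],\qquad X_{t+1}=X_t(I-\eta U_t^\top U_t)+\eta\,[\Sigma V^\top U_t;0].
\end{equation}
These are polynomials in $S$. Since $\fro{X_{t+1}}\le\fro{X_t}+\eta\fro{U_t}$, we have $\fro{X_t}\lesssim1$. Split $U_t=\hat U_t+\tilde U_t$ with $\hat U_t=JX_t$. Then $\tilde U_0=0$, $\row{\hat U_t}\lesssim n^{-1/2}$, and
\[
\hat U_{t+1}=\hat U_t(I-\eta U_t^\top U_t)+\eta MU_t .
\]

\emph{The remainder is small.} We drop the index $t$. Put $B_i=\sum_j\xi_{ij}u_ju_j^\top$ and $\tilde B_i=B_i-U^\top U=\sum_je_{ij}u_ju_j^\top$. Put also $\tilde M=E\circ M+\Xi\circ Z$. The algorithm reads $u_i^+=(I-\eta B_i)u_i+\eta((M+\tilde M)U)_i$. Subtracting the recursion for $\hat U$ gives
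\begin{equation}\label{eq:rem}
\tilde u_i^+=(I-\eta B_i)\tilde u_i-\eta\tilde B_i\hat u_i+\eta(\tilde MU)_i .
\end{equation}
A single $\tilde B_i$ need not be small, but $0\preceq\eta B_i\preceq I$ for every $i$. By \eqref{eq:had}, we have $\op{\tilde M}\lesssim\delta$ and $(\sum_i\fro{\tilde B_i}^2)^{1/2}\lesssim\delta\sqrt n$. So one step increases $\fro{\tilde U}$ by $\lesssim\eta\delta$, and therefore $\fro{\tilde U_t}\lesssim\delta$.

\emph{The remainder has a small Lipschitz constant.} Mark the run from $S'$ with primes. By \eqref{eq:rem},
\begin{align*}
\tilde u_i^+-\tilde u_i'^+={}&(I-\eta B_i)(\tilde u_i-\tilde u_i')-\eta(U^\top U-U'^\top U')\tilde u_i'-\eta(\tilde B_i-\tilde B_i')u_i'\\
&-\eta\tilde B_i(\hat u_i-\hat u_i')+\eta\big(\tilde M(U-U')\big)_i .
\end{align*}
By \eqref{eq:had}, $(\sum_i\fro{\tilde B_i-\tilde B_i'}^2)^{1/2}\lesssim\delta\sqrt n\fro{U-U'}$. Both runs have the same $J$, so $|\hat u_i-\hat u_i'|\lesssim n^{-1/2}\fro{X-X'}$. Hence each of the last four terms forms a matrix of Frobenius norm $\lesssim\eta\delta(\fro{X-X'}+\fro{\tilde U-\tilde U'})$. We sum over the steps and absorb the terms in $\tilde U-\tilde U'$, which is possible because $\delta\le1/b$. This yields
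\[
\fro{\tilde U_t-\tilde U_t'}\lesssim\delta\max_{s\le t}\fro{X_s-X_s'} .
\]

\emph{The error term.} Since $V^\top U_t=S_t+V^\top\tilde U_t$, recursion \eqref{eq:Xdef} has the form \eqref{eq:fam} with
\[
N_t=[\Sigma V^\top\tilde U_t;0]-X_t\big(\hat U_t^\top\tilde U_t+\tilde U_t^\top\hat U_t+\tilde U_t^\top\tilde U_t\big)+\eta AX_tH_t .
\]
Every term has a factor $\tilde U_t$ or $\eta$. So \eqref{eq:N} holds with a constant $\lesssim\delta+\eta$. The last claim of the lemma follows from $U_t-VS_t=WK_t+\tilde U_t$.
\end{proof}

\subsection{The shadow}
For $\omega\ge1$ and a finite sequence of matrices $D=(D_t)$, put $\wn D\omega=\max_t\omega^{-t}\fro{D_t}$. The following is the device behind Levinson's theorem \cite{Lev}. It needs no gaps between the eigenvalues of $\Sigma$.

\begin{lemma}\label{lem:bvp}
Let $\omega\ge1$ and $T'\le3T$. There is a linear map $\mathcal G_\omega$ that takes each sequence $(\Phi_t)_{t<T'}$ of $2r\times2r$ matrices to a solution $(\Gamma_t)_{t\le T'}$ of
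\begin{equation}\label{eq:Gamma}
\Gamma_{t+1}=\Lambda\Gamma_t\Lambda^{-1}+\eta\Phi_t ,
\end{equation}
such that $\wn\Gamma\omega\le b\wn\Phi\omega$ and the last $r$ rows of $\Gamma_0$ vanish.
\end{lemma}
\begin{proof}
Entry $(i,k)$ obeys a scalar recursion with multiplier $q=\Lambda_{ii}/\Lambda_{kk}$. If $q\le\omega$, solve it forward from zero, which gives $\eta\sum_{s<t}q^{t-1-s}(\Phi_s)_{ik}$. If $q>\omega$, solve it backward from zero at time $T'$, which gives $-\eta\sum_{s\ge t}q^{t-1-s}(\Phi_s)_{ik}$. In both cases $q^{t-1-s}\le\omega^{t-s}$. Hence $\fro{\Gamma_t}\le\eta\sum_s\omega^{t-s}\fro{\Phi_s}\le b\,\omega^t\wn\Phi\omega$. For $i>r$ we have $q\le1$, so these rows start from zero.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shadow}]
Let $G_t=X_t^\top X_t$. We show by induction that $\tr G_t^{-1}\le b+3b^2\eta t$, which is at most $4b^3$. This holds at $t=0$ because $G_0\succeq I$. By \eqref{eq:fam} and $\eta\le\eps$,
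\[
G_{t+1}=G_t+\eta\big(2X_t^\top AX_t-G_tH_t-H_tG_t\big)+O_*(\eta\eps).
\]
Expand the inverse to first order and use $A\succeq0$. This gives
\[
\tr G_{t+1}^{-1}\le\tr G_t^{-1}+2\eta\tr(H_tG_t^{-1})+O_*(\eta\eps).
\]
Here $\tr(H_tG_t^{-1})=\tr(Q_tX_tX_t^\dagger)\le r\op{Q_t}\le b^2$, which completes the induction. So $\op{X_t^\dagger}\lesssim1$.

We can therefore write the error multiplicatively:
\[
X_{t+1}=(I+\eta F_t)\Lambda X_t(I-\eta H_t),\qquad F_t=N_t\big(\Lambda X_t(I-\eta H_t)\big)^\dagger,\qquad\fro{F_t}\lesssim\eps .
\]
On the horizon $3T$, the map $\Gamma\mapsto\mathcal G_1\big((F_t\Lambda(I+\Gamma_t)\Lambda^{-1})_t\big)$ is a contraction in $\wn\cdot1$. Its fixed point satisfies $\fro{\Gamma_t}\lesssim\eps$ and
\[
I+\Gamma_{t+1}=(I+\eta F_t)\Lambda(I+\Gamma_t)\Lambda^{-1}.
\]
It follows that $Y_t=(I+\Gamma_t)^{-1}X_t$ obeys $Y_{t+1}=\Lambda Y_t(I-\eta H_t)$ and has the stated bounds. The last $r$ rows of $\Gamma_0$ vanish, so $Y_0$ has the same lower block as $X_0$.
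\end{proof}

\subsection{The linearized equation}
Fix $S$, with its matrices $H_t$ and its shadow $Y_t$. Let $P_t$ be the orthogonal projector onto the column space of $Y_t$. For a sequence $D=(D_0,\dots,D_T)$ of $2r\times r$ matrices, define its \emph{residual} $\Res D$ by
\begin{equation}\label{eq:lin}
D_{t+1}=\Lambda D_t(I-\eta H_t)-\eta\Lambda Y_t\big(D_t^\top Q_tY_t+Y_t^\top Q_tD_t\big)+\eta(\Res D)_t .
\end{equation}
The map $\Res$ is linear. Differences of nearby runs have small residuals. Precisely, let $D=X(S')-X(S'')$, and suppose that $X_t(S')$ and $X_t(S'')$ are within $\theta$ of $Y_t$. Then
\begin{equation}\label{eq:res}
\fro{(\Res D)_t}\lesssim\theta\max_{s\le t}\fro{D_s}.
\end{equation}
To see this, subtract the two copies of \eqref{eq:fam} and use \eqref{eq:N}. The derivative of the cubic map $X\mapsto XX^\top Q_tX$ varies by $O_*(\theta)$ on the ball of radius $\theta$ about $Y_t$, and $Y_t^\top Q_tY_t=H_t+O_*(\eps)$.

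The next lemma says that exponential growth can come only from the motion of the column space.

\begin{lemma}\label{lem:tan}
For every sequence $D$ and every $t\le T$,
\[
\fro{D_t}\lesssim\fro{D_0}+\max_{s<t}\fro{(\Res D)_s}+\max_{s\le t}\fro{(I-P_s)D_s}.
\]
\end{lemma}
\begin{proof}
Write $D_s=Y_s\Theta_s+D_s^\perp$, where $\Theta_s=Y_s^\dagger D_s$ and $D_s^\perp=(I-P_s)D_s$. Multiply \eqref{eq:lin} on the left by $Y_{s+1}^\dagger=(I-\eta H_s)^{-1}(\Lambda Y_s)^\dagger$. Since $Y_s^\top D_s^\perp=0$,
\[
(\Lambda Y_s)^\dagger\Lambda D_s^\perp=(Y_s^\top\Lambda^2Y_s)^{-1}Y_s^\top(\Lambda^2-I)D_s^\perp=O_*(\eta\fro{D_s^\perp}).
\]
To first order in $\eta$, the terms in $\Theta_s$ are $\Theta_s+\eta(H_s\Theta_s-\Theta_sH_s)-\eta(\Theta_s^\top H_s+H_s\Theta_s)$. With $\Psi_s=\Theta_s+\Theta_s^\top$ we obtain
\[
\Theta_{s+1}=\Theta_s-\eta\Psi_sH_s+\eta\Upsilon_s,\qquad\fro{\Upsilon_s}\lesssim\fro{D_s^\perp}+\fro{(\Res D)_s}+\eps\fro{\Theta_s}.
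\]
Adding the transpose gives $\Psi_{s+1}=\Psi_s-\eta(\Psi_sH_s+H_s\Psi_s)+\eta(\Upsilon_s+\Upsilon_s^\top)$. As $0\preceq\eta H_s\preceq I$, the linear part of this recursion does not increase the Frobenius norm. Hence $\max_{s\le t}\fro{\Psi_s}\lesssim\fro{\Theta_0}+\max_{s<t}\fro{\Upsilon_s}$. Summing the recursion for $\Theta$ gives the same bound for $\max_{s\le t}\fro{\Theta_s}$. The term $\eps\fro{\Theta_s}$ can be absorbed on the left, and the lemma follows.
\end{proof}

The motion of the column space is governed by \eqref{eq:Gamma}.

\begin{lemma}\label{lem:lift}
Let $\Gamma$ solve \eqref{eq:Gamma} with $\Phi_t=F_tY_{t+1}^\dagger$, for some $2r\times r$ matrices $F_t$. Let $D$ be the sequence with $D_0=\Gamma_0Y_0$ and $\Res D=F$. Then $(I-P_t)D_t=(I-P_t)\Gamma_tY_t$ for all $t$, and $\wn D\omega\lesssim\wn\Gamma\omega+\wn F\omega$ for all $\omega\ge1$.
\end{lemma}
\begin{proof}
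Assume the identity at time $t$. Modulo matrices whose columns lie in the span of $\Lambda Y_t$, which is the span of $Y_{t+1}$, equation \eqref{eq:lin} gives
\[
D_{t+1}\equiv\Lambda\Gamma_tY_t(I-\eta H_t)+\eta F_t=(\Lambda\Gamma_t\Lambda^{-1}+\eta\Phi_t)Y_{t+1}=\Gamma_{t+1}Y_{t+1}.
\]
This proves the identity. The norm bound then follows from Lemma~\ref{lem:tan}, which involves only times $s\le t$.
\end{proof}

\subsection{The volume of a tube}
\begin{proof}[Proof of Lemma~\ref{lem:tube}]
Let $\mathcal D$ be the space of sequences $D$ for which the lower block of $D_0$ is zero. Let $\mathcal H=\{D\in\mathcal D:\Res D=0\}$. This space has dimension $r^2$.

\emph{Step 1: two projections onto $\mathcal H$.} Let $\omega\in\{1,\lambda\}$. Given $F$, apply Lemma~\ref{lem:lift} with $\Gamma=\mathcal G_\omega\big((F_tY_{t+1}^\dagger)_t\big)$. This produces a sequence $\mathcal S_\omega F\in\mathcal D$, linear in $F$, with residual $F$ and with $\wn{\mathcal S_\omega F}\omega\lesssim\wn F\omega$. So $\pi_\omega=\mathrm{id}-\mathcal S_\omega\Res$ maps $\mathcal D$ linearly into $\mathcal H$.

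If $D=X(S')-X(S'')$ with $S',S''\in\mathcal O(S)$, then $D\in\mathcal D$, and \eqref{eq:res} gives
\begin{equation}\label{eq:cone}
\wn{D-\pi_\omega D}\omega\lesssim\theta\wn D\omega,\qquad\text{and so}\qquad\tfrac12\wn D\omega\le\wn{\pi_\omega D}\omega\le2\wn D\omega .
\end{equation}
By taking limits, \eqref{eq:cone} also holds for each directional derivative $D=\partial_\Delta X(S')$, where $S'\in\mathcal O(S)$ and $\Delta\in\R^{r\times r}$. For such a sequence, $\wn D\omega\ge\fro{D_0}=\fro\Delta$.

\emph{Step 2: a growing element of $\mathcal H$.} Since $S$ is stuck, $(I+\eta\Sigma)^T\tilde S$ has a singular value $\sigma\le1$. Let $a$ and $w$ be its left and right unit singular vectors. Then $[\sigma a;w]$ lies in the column space of $Y_T$, and $[a;-\sigma w]$ is orthogonal to that space. Put
\[
\Gamma_t=\Lambda^{t-T}\,[a;0]\,[0;w]^\top .
\]
This solves \eqref{eq:Gamma} with $\Phi=0$. Its last $r$ rows vanish, and $\fro{\Gamma_t}\le\lambda^{t-T}$. Lemma~\ref{lem:lift} gives $D^\star\in\mathcal H$ with $\wn{D^\star}\lambda\lesssim\lambda^{-T}$ and
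\[
[a;-\sigma w]^\top D_T^\star\,Y_T^\dagger[\sigma a;w]=[a;-\sigma w]^\top\Gamma_T[\sigma a;w]=1 .
\]
Hence $\fro{D_T^\star}\gtrsim1$.

\emph{Step 3: every point of the tube has an expanding direction.} Fix $S'\in\mathcal O(S)$. By \eqref{eq:cone}, the linear map $\Delta\mapsto\pi_\lambda\partial_\Delta X(S')$ is injective. It is therefore onto $\mathcal H$, by dimension. Choose $\Delta$ so that $D=\partial_\Delta X(S')$ has $\pi_\lambda D=D^\star$. Then
\[
\fro\Delta\le\wn D\lambda\lesssim\lambda^{-T},\qquad\fro{D_T-D_T^\star}\le\lambda^T\wn{D-\pi_\lambda D}\lambda\lesssim\theta .
\]
For $C_1$ large this gives $\fro{D_T}\gtrsim1$. Thus $\Delta\ne0$ and $\wn D1\gtrsim\lambda^T\fro\Delta$.

\emph{Step 4: change of variables.} By John's theorem there is a Euclidean norm on $\mathcal H$ that lies between $\wn\cdot1$ and $r\wn\cdot1$. Consider the polynomial map $\varphi(S')=\pi_1(X(S')-Y)$ from $\mathcal O(S)$ to $\mathcal H$. We use \eqref{eq:cone} with $\omega=1$. It shows that $\varphi$ is injective, and that its image has Euclidean diameter at most $4r\theta\le r$, hence volume at most $(2r)^{r^2}$. It also shows that all singular values of the derivative of $\varphi$ are at least $\frac12$. By Step 3 the largest one is $\gtrsim\lambda^T$. So the Jacobian determinant is $\gtrsim2^{-r^2}\lambda^T$ in absolute value throughout $\mathcal O(S)$, and the lemma follows.
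\end{proof}

\subsection{The number of tubes}
We use Warren's theorem \cite{War} in the form given in \cite{GJ}. If $m\ge k$, then $m$ real polynomials of degree at most $d$ in $k$ variables take at most $(8edm/k)^k$ sign patterns in $\{-,0,+\}^m$.

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Let $\gamma=\theta^2$, so that $\eta\le\eps\le\gamma$. The projector $P_t$ depends only on $t$ and $\tilde S$. By Cramer's rule, each of its entries is a ratio $q(\tilde S)/q_t(\tilde S)$ of polynomials of degree at most $2r$, where
\[
q_t(\tilde S)=\det\big(I+\tilde S^\top(I+\eta\Sigma)^{2t}\tilde S\big)>0 .
\]
Consider the polynomials $q-k\gamma q_t$ and $\tilde S_{ij}-k\gamma$. Here we range over all entries, all integers $|k|\le3b/\gamma$, and all $t\le T$ that are multiples of $\lfloor\gamma/\eta\rfloor$. There are $\lesssim\gamma^{-2}$ such polynomials, in $r^2$ variables. Put two points of $\mathcal B$ in the same class if their matrices $\tilde S$ give the same sign pattern. There are at most $b^{O(C_1r^2)}$ classes.

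Let $S$ and $S'$ be in one class. The entries of $\tilde S$ and $\tilde S'$ differ by at most $\gamma$. So do the entries of $P_t$ and $P_t'$ at the selected times. Since $\op{\Lambda-I}\le\eta$, each projector moves by at most $\eta$ per step in operator norm. Hence $\op{P_t-P_t'}\lesssim\gamma$ for all $t\le T$. Let $D=X(S')-X(S)$. By Lemma~\ref{lem:shadow},
\[
\fro{D_0}\lesssim\theta^2,\qquad(I-P_t)D_t=(P_t'-P_t)Y_t'+O_*(\eps)=O_*(\theta^2).
\]
Suppose that $\fro{D_s}\le\theta/2$ for all $s<t$. Then both runs are within $\theta$ of $Y_s$ at those times, and \eqref{eq:res} gives $\fro{(\Res D)_s}\lesssim\theta^2$. Lemma~\ref{lem:tan} now gives $\fro{D_t}\lesssim\theta^2$, so $\fro{D_t}\le\theta/2$ for $C_1$ large. By induction this holds for all $t\le T$. Hence $S'\in\mathcal O(S)$.
\end{proof}

\subsection{Convergence}
\begin{proof}[Proof of Lemma~\ref{lem:free}]
Let $2T\le t\le3T$. The upper block of $Y_t$ is $(I+\eta\Sigma)^t\tilde S$ times its lower block, and $\sigma_{\min}((I+\eta\Sigma)^t\tilde S)\ge\lambda^T\ge1/\eps$. So the lower block is $O_*(\eps)$. By Lemma~\ref{lem:shadow}, $\fro{K_t}\lesssim\eps$ and $\op{S_t^{-1}}\lesssim1$. Equation \eqref{eq:fam} becomes
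\[
S_{t+1}=S_t+\eta(\Sigma-S_tS_t^\top)S_t+O_*(\eta\eps).
\]
Let $\Psi_t=(S_tS_t^\top)^{-1}-\Sigma^{-1}$. Expanding the inverse gives
\[
\Psi_{t+1}=\Psi_t-\eta(\Sigma\Psi_t+\Psi_t\Sigma)+O_*(\eta\eps).
\]
The linear part contracts the Frobenius norm by the factor $1-2\eta/\kappa\le1/\lambda$. Hence $\fro{\Psi_{3T}}\lesssim\lambda^{-T}+\eps\lesssim\eps$. Finally, $S_tS_t^\top-\Sigma=-S_tS_t^\top\Psi_t\Sigma$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Write $U=U_t=U^\star+\Delta$, where $U^\star=V\Sigma^{1/2}O$ attains $\dist(U)$. Then $U^{\star\top}\Delta$ is symmetric. Let $F=UU^\top-M$. We have
\[
\fro{\Delta U^{\star\top}+U^\star\Delta^\top}^2\ge\frac2\kappa\fro\Delta^2,\qquad\fro{\Delta\Delta^\top}\le\frac{\fro\Delta}{4\sqrt\kappa}.
\]
So $\fro F\ge\fro\Delta/\sqrt\kappa$, and
\[
\ip{FU}\Delta=\tfrac12\ip F{F+\Delta\Delta^\top}\ge\frac3{8\kappa}\fro\Delta^2 .
\]
For the sampling error, write $F_{ij}=\ip{\Delta_i}{u_j}+\ip{u_i^\star}{\Delta_j}$. Then $\ip{(E\circ F)U}\Delta$ equals
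\[
\sum_i\Delta_i^\top\Big(\sum_je_{ij}u_j^\star u_j^{\star\top}\Big)\Delta_i+\sum_i\Delta_i^\top\Big(\sum_je_{ij}(u_ju_j^\top-u_j^\star u_j^{\star\top})\Big)\Delta_i+\sum_iu_i^{\star\top}\Big(\sum_je_{ij}\Delta_ju_j^\top\Big)\Delta_i .
\]
The first sum is at most $\delta\fro\Delta^2$ in absolute value, by \eqref{eq:reg}. All rows of $U$, $U^\star$ and $\Delta$ have length $\lesssim n^{-1/2}$, so by \eqref{eq:had} the other two sums are $O_*(\delta\fro\Delta^2)$. Hence $\ip{\nabla f(U)}\Delta\ge\fro\Delta^2/(4\kappa)$.

Row $i$ of $\nabla f(U)$ has length $\lesssim n^{-1}\sum_j|\xi_{ij}|(|\Delta_i|+|\Delta_j|)$. The bound on the row sums of $\Xi$ then gives $\fro{\nabla f(U)}\lesssim\fro\Delta$. Since $\eta\le\theta$, we conclude that
\[
\fro{\Delta-\eta\nabla f(U)}^2\le\Big(1-\frac\eta{4\kappa}\Big)\fro\Delta^2 .
\]
The noise adds $\eta(\Xi\circ Z)U$ to the next iterate, and $\fro U\le2\sqrt r$.
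\end{proof}

\section{Proof of Theorem~\ref{thm:rect}}
Let $s\in\{\pm1\}^n$ equal $+1$ on the rows of $L$ and $-1$ on the rows of $R$. Put $M=V\Sigma V^\top$ and $M_-=\diag(s)M\diag(s)$. The upper right block of $M$ is $M^\square$, so it suffices to bound $\fro{U_tU_t^\top-M}$. Note that $M_-\succeq0$ and $M_-V=0$.

Let $\xi_{ij}^\circ=\xi_{ji}^\circ=2/p$ if $i$ and $j$ index the row and the column of an observed entry, and let $\xi_{ij}^\circ=0$ otherwise. In this appendix we set $\xi_{ij}=\xi_{ij}^\circ+s_is_j$ and $e_{ij}=\xi_{ij}-1$. The $e_{ij}$ have mean zero and are independent up to symmetry. By Bernstein's inequality, with probability at least $1-n^{-10}$ the first and third conditions in \eqref{eq:reg} hold with $\delta=\alpha^{-C}$, and $\sum_j\xi_{ij}^\circ\le3n$ for all $i$. With $\Pi=L^\top L-R^\top R$, row $i$ of the gradient is
\begin{equation}\label{eq:rgrad}
\sum_j\xi_{ij}^\circ\big(\ip{u_i}{u_j}-M_{ij}\big)u_j+s_i\Pi u_i ,
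\end{equation}
or in matrix form, $\nabla g(U)=\big(\Xi\circ(UU^\top-M)\big)U+M_-U$.

The proof of Theorem~\ref{thm:main} uses the algorithm only through Lemmas~\ref{lem:red} and~\ref{lem:local}. We check that both remain true, with $Z=0$ and larger universal constants.

\emph{Lemma~\ref{lem:local}.} The new term in the gradient is $M_-U=M_-\Delta$. It has norm at most $\fro\Delta$ and nonnegative inner product with $\Delta$. Also $\sum_j|\xi_{ij}|\le4n$. The proof is otherwise unchanged.

\emph{Lemma~\ref{lem:red}: rows.} As in its proof, $\lesssim$ and $O_*$ now hide powers of $\alpha+\eta T$. Let $a_t=\op{\Pi_t}$, so that $a_0\le400\alpha^3$, and put $\chi=e(1+4\eta Ta_0)$. We prove by induction that
\begin{equation}\label{eq:rrow}
\prod_{k<t}(1+\eta a_k)\le\chi,\qquad n\row{U_t}^2\le\chi^2(400\alpha^3+12\alpha^2\eta T)\qquad(t\le4T).
\end{equation}
While the row bound holds, $\fro{\nabla g}\lesssim1$. The first part of \eqref{eq:rgrad} does not change $\Pi=\sum_is_iu_iu_i^\top$ to first order, since $s_i=-s_j$ whenever $\xi_{ij}^\circ\ne0$. So with $H=U^\top U$,
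\[
\Pi^+=(I-\eta H)\Pi(I-\eta H)+O_*(\eta^2).
\]
Let $w$ be a unit vector and $z=(I-\eta H)w$. Then $|z|^2+\eta z^\top Hz\le1$. Since $-H\preceq\Pi\preceq H$, we also have $|z^\top\Pi z|\le\min\{a_t|z|^2,z^\top Hz\}$. Together these give $|z^\top\Pi z|\le a_t/(1+\eta a_t)$, and so
\[
a_{t+1}\le\frac{a_t}{1+\eta a_t}+O_*(\eta^2).
\]
The map $a\mapsto a/(1+\eta a)$ is increasing and $1$-Lipschitz, so $a_t\le a_0/(1+\eta ta_0)+O_*(\eta)$. Summing gives $\eta\sum_{k\le t}a_k\le\log\chi$, which is the first bound in \eqref{eq:rrow} at time $t+1$. Lemma~\ref{lem:row}, applied with the weights $\xi^\circ$, gives
\[
|u_i^+|^2\le(1+\eta a_t)^2\big(|u_i|^2+3\eta\alpha^2/n\big),
\]
and the second bound follows.

\emph{Lemma~\ref{lem:red}: the small system.} Define $X_t$ by \eqref{eq:Xdef}. Put $J_t=[V,(I-\eta M_-)^tW]$, $Q_t=J_t^\top J_t$ and $\hat U_t=J_tX_t$. These $J_t$ do not depend on $S$, and $Q_t=\diag(I,*)$. The range of $M_-$ is spanned by $\diag(s)V$, so $\row{J_t}\lesssim n^{-1/2}$. Now
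\[
\hat U_{t+1}=(I-\eta M_-)\hat U_t(I-\eta U_t^\top U_t)+\eta MU_t ,
\]
and \eqref{eq:rem} becomes
\[
\tilde u_i^+=(I-\eta B_i)\tilde u_i-\eta(M_-\tilde U)_i-\eta\tilde B_i\hat u_i+\eta(\tilde MU)_i-\eta^2(M_-\hat UU^\top U)_i .
\]
Here $B_i=\sum_j\xi_{ij}^\circ u_ju_j^\top+s_i\Pi\succeq-a_tI$ and $\op{B_i}\lesssim1$. So the first two terms define a symmetric linear operator on $\R^{n\times r}$ with spectrum in $[0,1+\eta a_t]$. By \eqref{eq:rrow}, products of these operators over consecutive steps have norm at most $\chi\lesssim1$. The last term is $O_*(\eta^2)$, and so is its Lipschitz constant in $(X,\tilde U)$. Both estimates on $\tilde U$ therefore hold as before, with $\delta+\eta$ in place of $\delta$. The formula for $N_t$ is unchanged, and $U_t-VS_t=(I-\eta M_-)^tWK_t+\tilde U_t$. \qed

\section{Proof of Theorem~\ref{thm:noise}}
The proof of Theorem~\ref{thm:main} up to \eqref{eq:basin} allows the noise $Z$. For $3T\le t\le4T$, the row bound holds by Lemma~\ref{lem:red}. Since $16\kappa\sqrt r\op{\Xi\circ Z}\le1/(4\sqrt\kappa)$, Lemma~\ref{lem:local} keeps $\dist(U_t)\le1/(4\sqrt\kappa)$. It also gives
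\[
\dist(U_t)\le\tfrac14e^{-\eta(t-3T)/(8\kappa)}+16\kappa\sqrt r\,\op{\Xi\circ Z}.
\]
The theorem follows from $\fro{U_tU_t^\top-M}\le\frac94\dist(U_t)$ and $C_0\ge8$. \qed

\section{Proof of Theorem~\ref{thm:lb}}
Let $\eta t\le h/(2\mu^2r^2)$. Then $\eta t\sum_j\xi_{ij}M_{ij}^2\le h/n$ for every $i$. By induction and Lemma~\ref{lem:row}, no squared row length grows by more than $h/n$ up to step $t$. The hypothesis of that lemma holds throughout, because
\[
\sum_j\xi_{ij}|u_j|^2\le2n\cdot\frac{2h}n+\frac{40hp+h/n}p\le45h .
\]
Let $q_{j,s}=\ip{u_1}{u_j}$ at step $s$. Summing Lemma~\ref{lem:row} over time for a row $j\ge2$ gives $\eta\sum_{s<t}\xi_{1j}q_{j,s}^2\le2h/n$. At most $2np$ indices $j$ have $\xi_{1j}\ne0$, and $j=1$ is not one of them. Hence
\[
\eta\sum_{s<t}\sum_j\xi_{1j}q_{j,s}^2\le4hp .
\]
For the first row, dropping the nonnegative term of order $\eta^2$ gives
\[
|u_1^+|^2\ge|u_1|^2-2\eta\sum_j\xi_{1j}(q_{j,s}-M_{1j})q_{j,s}\ge|u_1|^2-\eta\sum_j\xi_{1j}\big(3q_{j,s}^2+M_{1j}^2\big).
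\]
So at step $t$ we have $|u_1|^2\ge20hp-12hp-h/n\ge7hp$. Since $M_{11}\le\mu r/n\le hp$, the $(1,1)$ entry of $U_tU_t^\top-M$ is at least $6hp$. \qed

\end{document}
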